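\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amssymb}

\def\intZ{\mathbb{Z}}
\def\ratQ{\mathbb{Q}}
\def\Hil{\mathcal{H}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}[section]

\begin{document}

\begin{center}
{\large\bf
Number of solutions to the $S$-unit equation $ax+by=1$
}

\bigskip

Keywords: {$S$-unit equation, number of solutions, consecutive smooth integers}

2020 Subject Class: {11D61, 11D45, 11J68}

\end{center}

Claude. Autonomous unpublished manuscript

\bigskip

\begin{abstract}
Let $K$ be a number field of degree $d$ and let $S$ be a set of $s$ places of $K$ which includes the infinite places. We prove that, for any nonzero $a$ and $b$ in $K$, the equation $ax+by=1$ has at most $C^d+C(8/e)^s$ solutions in $S$-units, where $C$ is an absolute constant. The base $8/e=2.943\ldots$ replaces the base 49 obtained by Evertse in 1984 and the base 45 obtained later by Hirata-Kohno, Kawashima, Po\"els, and Washio. In particular, for any set of $t$ primes, there are $O((8/e)^t)$ relations $n_1+n_2=n_3$ between coprime positive integers composed of these primes.

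We obtain two further results. The logarithmic heights of the solutions occupy only $O(s\log^2 2s)$ dyadic intervals, which is best possible apart from the logarithmic factor. Also, there are $O((8/5)^t)$ pairs of consecutive integers composed of $t$ given primes, which improves the bounds of St\o rmer and Lehmer.
\end{abstract}

\section{Introduction}

Let $K$ be a number field of degree $d$, let $S$ be a finite set of places of $K$ containing all the infinite places, and let $s=|S|$. For nonzero $a$ and $b$ in $K$, we write $N(a,b,S)$ for the number of pairs of $S$-units $(x,y)$ such that
$$ ax+by=1. \eqno{(1.1)}$$
Our subject is how fast $N(a,b,S)$ can grow with $s$. We begin with what is known.

The finiteness of $N(a,b,S)$ goes back to Siegel, Mahler, and Lang (see \cite{EG}). Apart from finitely many classes of pairs $(a,b)$ for each $S$, there are at most two solutions \cite{EGST}. The following upper bounds hold without exception, and depend neither on $a$ and $b$ nor on which places lie in $S$:

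(1) (J.-H. Evertse \cite{E1}) $N(a,b,S)\le 3\cdot 7^{d+2s}$.

(2) (F. Beukers and H. P. Schlickewei \cite{BS}) The equation $X+Y=1$ has at most $2^{8r+8}$ solutions in a subgroup of $(\mathbb{C}^*)^2$ of rank $r$.

(3) (N. Hirata-Kohno, M. Kawashima, A. Po\"els, and Y. Washio \cite{HKPW}) $N(a,b,S)\le (3.1+5\cdot 3.4^d)\,45^s$.

As far as we know, 45 is the smallest base in the literature, even for $K=\ratQ$ and $a=b=1$. For that case there are the following lower bounds, each valid for suitable arbitrarily large sets $S$:

(4) (P. Erd\H os, C. L. Stewart, and R. Tijdeman \cite{EST}) $N(1,1,S)>\exp((4-\epsilon)\sqrt{s/\log s})$.

(5) (S. Konyagin and K. Soundararajan \cite{KS}) $N(1,1,S)>\exp(s^{2-\sqrt2-\epsilon})$.

It is conjectured in \cite{EST} that $N(1,1,S)<\exp(s^{2/3+\epsilon})$ when $K=\ratQ$ and $s$ is large. We do not prove this conjecture, nor any subexponential bound. We will show that the base 45 can be replaced by a number less than 3.

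The usual way to count solutions is to divide them into classes whose members behave almost identically at every place in $S$, and then to bound the size of each class. The large bases above come from the number of classes. We avoid such classes in two ways.

First, we bound the number of orders of magnitude which the height of a solution can have (Propositions 3.1 and 3.2). Here we use Roth's method with about $s\log s$ variables, and with this many variables the solutions need not resemble each other at all. The auxiliary polynomial is obtained from the law of large numbers applied at each place, as in the work of Faltings and W\"ustholz \cite{FW}, and we use Evertse's form \cite{E2} of Roth's lemma.

Second, we count solutions of about the same height (Proposition 3.3). The product formula makes these solutions into well separated points of a Hilbert space, so that a ball of a certain radius can hold only a bounded number of them. We construct a random ball of this radius which has a good chance of containing any given solution. Averaging of this kind goes back to Blichfeldt \cite{Bl} and is familiar from the Elias bound for codes (see \cite{vL}). Packing bounds have been applied to integral points on elliptic curves by Helfgott and Venkatesh \cite{HV}. The constant $8/e$ comes from our choice of the distribution of the center of the ball.

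Theorem 1.1, stated below, is proved in Section 4. Theorem 4.1 is its form for rational integers, and Theorem 4.2 shows that our bound on the number of orders of magnitude is nearly sharp. In Section 5 we treat consecutive integers, for which Theorem 5.1 gives the base $8/5$.

\begin{Theorem}
There is an effectively computable absolute constant $C$ such that, for all $K$, $S$, $a$, and $b$ as above,
$$ N(a,b,S)\le C^d+C\left(\frac{8}{e}\right)^s. $$
\end{Theorem}

For each fixed degree this improves (1) and (3) for all large $s$. We have not computed $C$, and we claim no improvement when $s$ is small or is comparable to $d$.

\section{Lemmas}

If $v$ is an infinite place of $K$ given by an embedding $\sigma$, let $\epsilon_v=1/d$ or $2/d$ according as $\sigma$ is real or not, and let $|z|_v=|\sigma z|^{\epsilon_v}$. If $v$ is given by a prime ideal $\mathfrak p$, let $\epsilon_v=0$ and $|z|_v=({\rm N}\mathfrak p)^{-{\rm ord}_{\mathfrak p}(z)/d}$. Then $\sum_v\epsilon_v=1$, and $\prod_v|z|_v=1$ for $z\ne0$. Sums and products over $v$ run over all places unless otherwise indicated. All constants implied by $O$ are absolute and effectively computable.

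We use the three linear forms
$$ \ell_1(X,Y)=X,\quad \ell_2(X,Y)=Y-X,\quad \ell_3(X,Y)=Y, $$
and we write $\ell_j(u)$ for $\ell_j(u,1)$. For $u\in K$ with $u\ne0,1$, let
$$ M_v(u)=\max_j|\ell_j(u)|_v,\qquad h(u)=\sum_v\log M_v(u). $$
We call $h(u)$ the height of $u$. If $h_W$ is the absolute logarithmic Weil height, then $h_W(u)\le h(u)\le h_W(u)+\log2$. Let
$$ \lambda_{v,j}(u)=\max\Bigl(0,\ \log\frac{M_v(u)}{|\ell_j(u)|_v}-\epsilon_v\log2\Bigr),\qquad \lambda_v(u)=\sum_{j=1}^3\lambda_{v,j}(u), $$
so that
$$ |\ell_j(u)|_v\le M_v(u)e^{-\lambda_{v,j}(u)}. \eqno{(2.1)}$$

\begin{Lemma}
For each place $v$, at most one of $\lambda_{v,1}(u)$, $\lambda_{v,2}(u)$, $\lambda_{v,3}(u)$ is nonzero. For each $j$,
$$ h(u)-\log2\le\sum_v\lambda_{v,j}(u)\le h(u). $$
\end{Lemma}

\begin{proof}
Each $\ell_j(u)$ is a sum or difference of the other two. So the second largest of the numbers $|\ell_j(u)|_v$ is at least $2^{-\epsilon_v}M_v(u)$, which gives the first statement. The numbers $\log(M_v(u)/|\ell_j(u)|_v)$ are nonnegative, and by the product formula their sum over $v$ is $h(u)$. This gives the second statement.
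\end{proof}

We call $u$ Type A, B, or C for $v$ according as $\lambda_{v,1}(u)$, $\lambda_{v,2}(u)$, or $\lambda_{v,3}(u)$ is positive, and Type O for $v$ if all three vanish. These are the names which Scott and Styer \cite{ScSt} use in sorting the solutions of $a^x+b^y=c^z$ by the term having the largest valuation at a given prime. We will need to record both the Type and the size of $\lambda_v(u)$.

From now on we identify a solution $(x,y)$ to (1.1) with the number $u=ax$, so that $1-u=by$. For $v\notin S$ the numbers $\lambda_{v,j}(u)$ are the same for all solutions. Thus
$$ E=\sum_{v\notin S}\lambda_v(u) $$
depends only on $a$, $b$, and $S$, and by Lemma 1 every solution satisfies
$$ 3h(u)-3\log2\le E+\sum_{v\in S}\lambda_v(u)\le3h(u). \eqno{(2.2)}$$

Let $\Hil$ be the real Hilbert space $L^2(0,\infty)^3$. For $\lambda\ge0$, let $\chi_{j,\lambda}\in\Hil$ have the characteristic function of $(0,\lambda)$ as its $j$th component and zero as its other components. To a solution $u$ we attach the vector
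$$ w(u)=\Bigl(\sum_{j=1}^3\chi_{j,\lambda_{v,j}(u)}\Bigr)_{v\in S}\in\Hil^s. $$
By Lemma 1 each coordinate of $w(u)$ is a single $\chi_{j,\lambda}$, and by (2.2)
$$ \|w(u)\|^2=\sum_{v\in S}\lambda_v(u)\le3h(u). \eqno{(2.3)}$$

The next lemma is the standard gap principle, written in terms of these vectors.

\begin{Lemma}
If $u$ and $u'$ are distinct solutions to (1.1), then
$$ \|w(u)-w(u')\|^2\ge h(u)+h(u')-8\log2. $$
\end{Lemma}

\begin{proof}
Let $m_v=\sum_j\min(\lambda_{v,j}(u),\lambda_{v,j}(u'))$. By Lemma 1, $m_v$ is equal to one of the three terms in this sum, say the $j$th. For $i\ne j$ we have
$$ u-u'=\pm\bigl(\ell_j(u)\ell_i(u')-\ell_i(u)\ell_j(u')\bigr), $$
so that (2.1) gives $|u-u'|_v\le2^{\epsilon_v}M_v(u)M_v(u')e^{-m_v}$. By the product formula,
$$ \sum_vm_v\le h(u)+h(u')+\log2. \eqno{(2.4)}$$
Since $\lambda_{v,j}(u)=\lambda_{v,j}(u')$ for $v\notin S$,
$$ \|w(u)-w(u')\|^2=\sum_v\sum_j|\lambda_{v,j}(u)-\lambda_{v,j}(u')|=\sum_v\bigl(\lambda_v(u)+\lambda_v(u')-2m_v\bigr). $$
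The lemma now follows from Lemma 1 and (2.4).
\end{proof}

The following four lemmas do not involve (1.1). The first is Blichfeldt's inequality \cite{Bl}.

\begin{Lemma}
Let $T>0$ and $0<\eta<1$. Let $w_1,\dots,w_n$ and $F$ be points of a real Hilbert space with $\|w_i-w_j\|^2\ge2T$ for $i\ne j$ and $\|w_i-F\|^2\le(1-\eta)T$ for all $i$. Then $n\le1/\eta$.
\end{Lemma}

\begin{proof}
We can take $F=0$. Then
$$ n(n-1)T\le\sum_{i<j}\|w_i-w_j\|^2=n\sum_i\|w_i\|^2-\Bigl\|\sum_iw_i\Bigr\|^2\le n^2(1-\eta)T, $$
so that $n\eta\le1$.
\end{proof}

\begin{Lemma}
For each $T>0$ there is an effectively computable $C_T$, depending only on $T$, such that at most $C_T^d$ elements $u$ of $K$ satisfy $h_W(u)\le T$.
\end{Lemma}

\begin{proof}
The denominator ideal $\mathfrak b$ of such an element $u$ has norm at most $e^{dT}$. The number of ideals with this property is at most $e^{2dT}\zeta_K(2)\le(e^{2T}\zeta(2))^d$. For each of the $d$ embeddings $\sigma$ of $K$ in $\mathbb C$, let $k_\sigma$ be the least nonnegative integer with $|\sigma u|\le e^{k_\sigma}$. Then $\sum k_\sigma\le d(T+1)$, so there are at most $2^{d(T+2)}$ possibilities for the $k_\sigma$.

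Fix $\mathfrak b$ and the $k_\sigma$, and let $\delta=e^{-2T-1}$. For each $\sigma$, divide the disc $|z|\le e^{k_\sigma}$ into at most $(4/\delta)^2$ pieces of diameter less than $\delta e^{k_\sigma}$. If $\sigma u$ and $\sigma u'$ lie in the same piece for every $\sigma$, then
$$ |{\rm N}(u-u')|<\delta^de^{d(T+1)}=e^{-dT}\le1/{\rm N}\mathfrak b. $$
Since $u-u'\in\mathfrak b^{-1}$, this requires $u=u'$. So each choice of $\mathfrak b$ and the $k_\sigma$ gives at most $(4/\delta)^{2d}$ elements $u$.
\end{proof}

\begin{Lemma}
Let $r_1,\dots,r_m$ be positive integers, let $\lambda_1,\dots,\lambda_m$ be nonnegative real numbers not all zero, and let $\tau>0$. Among the integer tuples $(n_1,\dots,n_m)$ with $0\le n_i\le r_i$, the proportion satisfying
$$ \sum_in_i\lambda_i<\frac12\sum_ir_i\lambda_i-\tau $$
is at most $\exp\bigl(-2\tau^2/\sum_i(r_i\lambda_i)^2\bigr)$.
\end{Lemma}

\begin{proof}
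Apply Hoeffding's inequality \cite[Theorem 2]{Ho} to the independent random variables $-n_i\lambda_i$.
\end{proof}

By the length $|P|$ of a polynomial $P$ with integer coefficients we mean the sum of the absolute values of its coefficients.

\begin{Lemma}
Let $m\ge2$, let $r_1,\dots,r_m$ be positive integers with $r_i/r_{i+1}\ge20m^2$ for $1\le i<m$, and let $R=r_1+\dots+r_m$. Let $P\in\intZ[X_1,\dots,X_m]$ be nonzero and of degree at most $r_i$ in $X_i$. Let $u_1,\dots,u_m$ be algebraic numbers such that
$$ r_i\,h_W(u_i)>(30m^2)^m(R+\log|P|),\quad 1\le i\le m. \eqno{(2.5)}$$
Then there are nonnegative integers $q_i$ with $\sum q_i/r_i<m/10$ such that $\partial^{q_1+\dots+q_m}P/\partial X_1^{q_1}\cdots\partial X_m^{q_m}$ does not vanish at $(u_1,\dots,u_m)$.
\end{Lemma}

\begin{proof}
This is Evertse's version of Roth's lemma \cite[Theorem 3]{E2} with $\varepsilon=m/10$, stated inhomogeneously. The Euclidean heights used there are at least $\exp h_W(u_i)$ for the points and at most $|P|$ for the polynomial.
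\end{proof}

We now define the centers of the balls to which Lemma 3 will be applied. There are two cases, the first for Section 4 and the second for Section 5:

Case I: $k=3$, $\alpha=2/3$.

Case II: $k=2$, $\alpha=1/2$.

\noindent In either case let $\rho=1-\alpha$. On the set of triples $\mathbf p=(p_1,p_2,p_3)$ of positive numbers with sum 1, let $\Delta$ be the Dirichlet probability measure, with density proportional to
$$ p_1^{\alpha-1}p_2^{\alpha-1}p_3^{1-2\alpha}. $$
We recall its standard properties. It is symmetric in $p_1,\dots,p_k$. For $j\le k$, the variable $p_j$ has density proportional to $p^{\alpha-1}(1-p)^{1-\alpha}$. The two ratios $\omega_i=p_i/(1-p_j)$ with $i\ne j$ have beta distributions and are independent of $p_j$.

For $0<p<1$, let
$$ f_p(\theta)=\frac{pe^{-\theta}}{1-p+pe^{-\theta}},\qquad \psi(p)=-\log(1-p)-p. $$
The function $\psi$ is positive and increasing. Direct integration, using $f_p'=-f_p(1-f_p)$, gives
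$$ \int_0^\tau f_p(\theta)\,d\theta=-\log(1-p+pe^{-\tau}),\qquad \int_0^\infty f_p(\theta)^2\,d\theta=\psi(p). \eqno{(2.6)}$$
For $\beta>0$, let $F_{\mathbf p,\beta}\in\Hil$ have $j$th component $f_{p_j}(\beta\theta)$ for $j\le k$ and zero for $j>k$. Let
$$ G(\mathbf p)=\prod_{j=1}^k\frac{e^{-p_j}}{1-p_j},\qquad \gamma=\int G\,d\Delta, $$
and, for $j\le k$ and $\tau\ge0$, let
$$ Z_{j,\tau}(\mathbf p)=\tau+2\log(1-p_j+p_je^{-\tau})+\log G(\mathbf p). $$
Expanding the square and using (2.6), we find that
$$ \beta\,\|\chi_{j,\lambda}-F_{\mathbf p,\beta}\|^2=Z_{j,\beta\lambda}(\mathbf p). \eqno{(2.7)}$$

\begin{Lemma}
We have $\gamma<8/e$ in Case I and $\gamma<8/5$ in Case II.
\end{Lemma}

\begin{proof}
First consider Case I. Since $p_1+p_2+p_3=1$, we have the identity
$$ \sum_{j=1}^3\frac1{1-p_j}-1=\frac{1+p_1p_2p_3}{(1-p_1)(1-p_2)(1-p_3)}, $$
and the right side exceeds $eG(\mathbf p)$. The mean of $1/(1-p_j)$ is $B(\frac23,\frac13)/B(\frac23,\frac43)=3$, where $B$ is the beta function. So $e\gamma<9-1=8$.

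Now consider Case II, and let $\phi(p)=e^{-p}/(1-p)$. Since $0\le\phi(p)-1\le p^2/(2-2p)$ and $p_1+p_2<1$, we have $(\phi(p_1)-1)(\phi(p_2)-1)\le p_1p_2/4$, that is,
$$ G(\mathbf p)\le\phi(p_1)+\phi(p_2)-1+\frac{p_1p_2}4. $$
The mean of $p_1p_2$ is $1/24$. Bounding $e^{-p}$ above by its Taylor polynomial of degree four, we see that the mean of $\phi(p_1)$ is
$$ \frac2\pi\int_0^1\frac{e^{-p}\,dp}{\sqrt{p(1-p)}}\le2\Bigl(1-\frac12+\frac3{16}-\frac5{96}+\frac{35}{3072}\Bigr)<1.294. $$
So $\gamma<2.588-1+\frac1{96}<1.6$.
\end{proof}

Let $\nu$ be the probability measure given by $d\nu=\gamma^{-1}G\,d\Delta$. For $j\le k$ and $\tau\ge0$, define a measure $\mu_{j,\tau}$ by
$$ d\mu_{j,\tau}=\gamma\exp(\rho\tau-Z_{j,\tau})\,d\nu. \eqno{(2.8)}$$
The reason for our choice of $\Delta$ and $f_p$ is that the total mass of $\mu_{j,\tau}$ does not depend on $\tau$.

\begin{Lemma}
Each $\mu_{j,\tau}$ is a probability measure. The mean $g(\tau)$ of $Z_{j,\tau}$ with respect to $\mu_{j,\tau}$ does not depend on $j$. There are positive absolute constants $c_1$, $c_2$, $c_3$ such that, for all $\tau,\tau'\ge0$,
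$$ c_1\le g(\tau)\le c_2,\qquad |g(\tau)-g(\tau')|\le|\tau-\tau'|, $$
and the variance of $Z_{j,\tau}$ with respect to $\mu_{j,\tau}$ is at most $c_3$.
\end{Lemma}

\begin{proof}
Write $p=p_j$. By (2.8),
$$ d\mu_{j,\tau}=e^{-\alpha\tau}(1-p+pe^{-\tau})^{-2}\,d\Delta. $$
The substitution $z=f_p(\tau)$ maps $0<p<1$ onto $0<z<1$, and
$$ z^{\alpha-1}(1-z)^{1-\alpha}\,dz=e^{-\alpha\tau}(1-p+pe^{-\tau})^{-2}\,p^{\alpha-1}(1-p)^{1-\alpha}\,dp. $$
So $\mu_{j,\tau}$ is a probability measure, and the joint distribution of $z$ and the $\omega_i$ under $\mu_{j,\tau}$ is that of $p$ and the $\omega_i$ under $\Delta$. In particular, this distribution does not depend on $\tau$. By symmetry, $g$ does not depend on $j$.

Now regard $p$ as a function of $z$ and $\tau$. Then $p\ge z$ and $\partial p/\partial\tau=p(1-p)$, and $p_i=(1-p)\omega_i$ for $i\ne j$. Since $z(1-z)=p(1-p)e^{-\tau}(1-p+pe^{-\tau})^{-2}$, we have
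$$ Z_{j,\tau}=-\log(z(1-z))+\log p-p+\sum_{i\le k,\ i\ne j}\psi(p_i). \eqno{(2.9)}$$
The function $\log p-p$ is negative and increasing on $(0,1)$, so that
$$ \psi(z)\le Z_{j,\tau}\le-\log(z(1-z))+\sum_{i\le k,\ i\ne j}\psi(\omega_i). $$
Neither bound involves $\tau$. The lower bound is positive and the upper bound is square integrable, which gives $c_1$, $c_2$, and $c_3$. Finally, differentiating (2.9) with $z$ and the $\omega_i$ fixed, we obtain
$$ \frac{\partial Z_{j,\tau}}{\partial\tau}=(1-p)^2-\sum_{i\le k,\ i\ne j}\frac{p\,p_i^2}{1-p_i}. $$
This lies between $-1$ and $1$, since $p\le1-p_i$. So $|g(\tau)-g(\tau')|\le|\tau-\tau'|$.
\end{proof}

\section{Preliminary Propositions}

Let $E$ be as in (2.2), and let
$$ m=\lceil150\,s\log2s\rceil, $$
so that $m>100$.

\begin{Proposition}
There do not exist solutions $u_1,\dots,u_m$ to (1.1) with
$$ h(u_1)\ge\max(20E,m^{4m}),\qquad h(u_{i+1})\ge m^3h(u_i)\quad(1\le i<m). \eqno{(3.1)}$$
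\end{Proposition}

\begin{proof}
Suppose such solutions exist. Write $h_i=h(u_i)$, and let
$$ D=100h_m,\qquad r_i=\lfloor D/h_i\rfloor,\qquad R=r_1+\dots+r_m. $$
Then
$$ 0.99D\le r_ih_i\le D,\qquad R\le mD/h_1. \eqno{(3.2)}$$
For $v\in S$ let
$$ W_v=\sum_{i=1}^mr_i\lambda_v(u_i),\qquad \tau_v=\sqrt{\tfrac12DW_v\log2s}. $$
By (2.2) and (3.1), $2.9h_i\le\sum_{v\in S}\lambda_v(u_i)\le3h_i$, so that
$$ 2.9\sum_ir_ih_i\le\sum_{v\in S}W_v\le3mD. \eqno{(3.3)}$$
By the Cauchy--Schwarz inequality and the choice of $m$,
$$ \sum_{v\in S}\tau_v\le D\sqrt{\tfrac32ms\log2s}\le0.1mD. \eqno{(3.4)}$$

We first construct an auxiliary polynomial. Consider polynomials with integer coefficients in $X_1,Y_1,\dots,X_m,Y_m$ which are homogeneous of degree $r_i$ in $(X_i,Y_i)$ for each $i$. They have $J=\prod(r_i+1)\le2^R$ coefficients. For each $v\in S$ and each $i$, choose $j$ with $\lambda_{v,j}(u_i)=\lambda_v(u_i)$; this $j$ is given by the Type of $u_i$ for $v$, and is arbitrary for Type O. Let $\xi_{v,i}=\ell_j(X_i,Y_i)$, and let $\zeta_{v,i}=\ell_{j'}(X_i,Y_i)$ for some $j'\ne j$. Both $X_i$ and $Y_i$ are linear combinations of $\xi_{v,i}$ and $\zeta_{v,i}$ with coefficients $0$ or $\pm1$. So each of our polynomials has a unique expansion, with integer coefficients, in the monomials
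$$ \prod_{i=1}^m\xi_{v,i}^{n_i}\zeta_{v,i}^{r_i-n_i}. $$
We call this its $v$-expansion. Passing to the $v$-expansion multiplies the length by at most $2^R$. By the $v$-weight of a monomial in which each $\xi_{v,i}$ has exponent $n_i$ we mean $\sum n_i\lambda_v(u_i)$.

By Lemma 1, $r_i\lambda_v(u_i)\le r_ih_i\le D$, so that $\sum_i(r_i\lambda_v(u_i))^2\le DW_v$. By Lemma 5, at most $J/(2s)$ of the above monomials have $v$-weight less than $\frac12W_v-\tau_v$ (if $W_v=0$ there are none). We require that, for every $v\in S$, these monomials be absent from the $v$-expansion. This imposes at most $J/2$ linear equations on $J$ unknowns, with integer coefficients of absolute value at most $2^R$. By Siegel's lemma \cite[Lemma 2.9.1]{BG}, there is a nonzero solution $P$ whose coefficients are integers of absolute value at most $J2^R$. Thus $|P|\le8^R$.

Next we apply Lemma 6 to $P$ with $Y_1=\dots=Y_m=1$. By (3.1) and (3.2), $r_i/r_{i+1}\ge0.99m^3\ge20m^2$. The left side of (2.5) is at least $r_i(h_i-\log2)>D/2$, while the right side is at most
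$$ m^{3m}\cdot4R\le4m^{1-m}D<D/2. $$
So there are $q_1,\dots,q_m$ with $\sum q_i/r_i<m/10$ such that
$$ P^*=\Bigl(\prod_{i=1}^m\frac1{q_i!}\frac{\partial^{q_i}}{\partial X_i^{q_i}}\Bigr)P $$
takes a nonzero value $\kappa\in K$ at $X_i=u_i$, $Y_i=1$. The polynomial $P^*$ has integer coefficients and length at most $16^R$, so its $v$-expansion has length at most $32^R$. An application of $\partial/\partial X_i$ lowers the exponent of $\xi_{v,i}$ by at most one. So every monomial in the $v$-expansion of $P^*$ has $v$-weight at least
$$ B_v=\tfrac12W_v-\tau_v-\sum_iq_i\lambda_v(u_i). $$
By (2.2) and (3.2),
$$ \sum_{v\in S}\sum_iq_i\lambda_v(u_i)\le3\sum_iq_ih_i\le3D\sum_iq_i/r_i<0.3mD, $$
which, together with (3.3) and (3.4), gives
$$ \sum_{v\in S}B_v\ge1.45\sum_ir_ih_i-0.4mD. \eqno{(3.5)}$$

Finally we estimate $\kappa$ at every place. Let $B_v=0$ for $v\notin S$. We use the $v$-expansion and (2.1) when $v\in S$, and the ordinary expansion when $v\notin S$. Since $M_v(u_i)\ge1$, in both cases we obtain
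$$ |\kappa|_v\le32^{R\epsilon_v}e^{-B_v}\prod_iM_v(u_i)^{r_i}. $$
By the product formula, $\sum_{v\in S}B_v\le\sum_ir_ih_i+R\log32$. Comparing this with (3.5) and using (3.2), we find that
$$ 0.45\cdot0.99\le0.4+\frac{\log32}{h_1}, $$
which is false since $h_1>100$.
\end{proof}

Let $L(a,b,S)$ be the number of nonnegative integers $n$ for which (1.1) has a solution $u$ with $2^n\le h(u)<2^{n+1}$.

\begin{Proposition}
$L(a,b,S)=O(s\log^22s)$.
\end{Proposition}

\begin{proof}
The solutions with $h(u)<m^{4m}$ give $O(m\log m)$ values of $n$. By (2.2) every solution has $h(u)\ge E/3$, so the solutions with $h(u)<20E$ give at most seven values of $n$. Among the remaining solutions, choose $u_1$ of least height, then $u_2$ of least height subject to $h(u_2)\ge m^3h(u_1)$, and so on (these minima exist by Lemma 4). By Proposition 3.1 this stops after fewer than $m$ steps. So the remaining heights lie in fewer than $m$ intervals $[h(u_i),m^3h(u_i))$, each of which gives $O(\log m)$ values of $n$. Since $m\log m=O(s\log^22s)$, the proposition follows.
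\end{proof}

The next proposition holds in both Case I and Case II, with $k$, $\rho$, and $\gamma$ as in Section 2.

\begin{Proposition}
For each $\gamma'>\gamma$ there are effectively computable positive numbers $\eta$ and $C'$, depending only on $\gamma'$, with the following property. Let $s$ be any positive integer and let $T>0$. Let $\mathcal W$ be a set of vectors in $\Hil^s$, all of whose coordinates have the form $\chi_{j,\lambda}$ with $j\le k$. Suppose that
$$ \rho\|w\|^2\le(1+\eta)T,\qquad \|w-w'\|^2\ge2T \eqno{(3.6)}$$
for all $w\in\mathcal W$ and all $w'\in\mathcal W$ other than $w$. Then $|\mathcal W|\le C'\gamma'^s$.
\end{Proposition}

\begin{proof}
Let $c_1$, $c_2$, $c_3$ be as in Lemma 8, and choose $\eta$ with $0<\eta<1/10$ and $\gamma e^{12c_2\eta}\le\gamma'$. We can assume
$$ s\ge2c_3/(\eta c_1)^2, \eqno{(3.7)}$$
since otherwise we can append a bounded number of zero coordinates and enlarge $C'$. Let $I$ be the interval $[c_1s/T,\,2c_2s/T]$. Choose a set $\mathcal B\subset I$ with $O(1/\eta)$ elements such that every point of $I$ is within $\eta c_1s/(5T)$ of a point of $\mathcal B$.

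Let $w=(\chi_{j_v,\lambda_v})_{1\le v\le s}$ belong to $\mathcal W$. We begin by choosing a scale $\beta\in\mathcal B$ for $w$. Let
$$ \Phi(\beta)=\sum_{v=1}^sg(\beta\lambda_v)-(1-3\eta)\beta T. $$
By Lemma 8, $\Phi$ is positive at the left end of $I$ and negative at the right end. By (3.6), $\sum\lambda_v=\|w\|^2<4T$, so that Lemma 8 also gives $|\Phi(\beta)-\Phi(\beta')|\le5T|\beta-\beta'|$. So there is a $\beta=\beta(w)$ in $\mathcal B$ with
$$ |\Phi(\beta)|\le\eta c_1s\le\eta\beta T. \eqno{(3.8)}$$

With this $\beta$, each $s$-tuple $(\mathbf p_1,\dots,\mathbf p_s)$ of triples gives a point
$$ F=(F_{\mathbf p_1,\beta},\dots,F_{\mathbf p_s,\beta})\in\Hil^s. $$
Let $\mu$ be the product of the probability measures $\mu_{j_v,\beta\lambda_v}$ for $1\le v\le s$. By (2.7),
$$ \beta\|w-F\|^2=\sum_{v=1}^sZ_{j_v,\beta\lambda_v}(\mathbf p_v). $$
With respect to $\mu$ the terms on the right are independent. By Lemma 8 their sum has variance at most $c_3s$, and by (3.8) its mean lies between $(1-4\eta)\beta T$ and $(1-2\eta)\beta T$. Let $\Omega_w$ be the set of $s$-tuples for which
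$$ (1-5\eta)T\le\|w-F\|^2\le(1-\eta)T. \eqno{(3.9)}$$
Since $\eta\beta T\ge\eta c_1s$, Chebyshev's inequality and (3.7) give $\mu(\Omega_w)\ge1/2$.

The measure $\mu$ depends on $w$, so we compare it with the product measure $\nu^s$, which does not. By (2.7), (2.8), (3.6), and (3.9), on $\Omega_w$ we have
$$ \frac{d\mu}{d\nu^s}=\gamma^s\exp\bigl(\beta(\rho\|w\|^2-\|w-F\|^2)\bigr)\le\gamma^se^{6\eta\beta T}\le\gamma^se^{12c_2\eta s}\le\gamma'^s. $$
Therefore
$$ \nu^s(\Omega_w)\ge\tfrac12\gamma'^{-s}. \eqno{(3.10)}$$

Now fix $\beta\in\mathcal B$ and consider those $w$ with $\beta(w)=\beta$. For a given $s$-tuple, the point $F$ is the same for all these $w$. By Lemma 3, (3.6), and (3.9), no $s$-tuple lies in more than $1/\eta$ of the corresponding sets $\Omega_w$. Since $\nu^s$ is a probability measure, (3.10) shows that there are at most $2\gamma'^s/\eta$ such $w$. Summing over $\beta\in\mathcal B$ completes the proof.
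\end{proof}

\section{Proof of Theorem 1.1 and further results}

\begin{proof}[Proof of Theorem 1.1]
We use Case I, so that $\rho=1/3$. By Lemma 7 we can fix $\gamma'$ with $\gamma<\gamma'<8/e$. Let $\eta$ and $C'$ be as in Proposition 3.3, fix $\delta$ with $0<\delta<1$ and $1+\delta\le(1+\eta)(1-\delta)$, and let $T_0=(4\log2)/\delta$. All of these are absolute constants.

Let $U\ge T_0$ and $T=(1-\delta)U$, and consider the solutions $u$ with
$$ U\le h(u)\le(1+\delta)U. \eqno{(4.1)}$$
By (2.3), each of them satisfies
$$ \rho\|w(u)\|^2\le(1+\delta)U\le(1+\eta)T. $$
By Lemma 2, any two of them satisfy
$$ \|w(u)-w(u')\|^2\ge2U-8\log2\ge2T. $$
So the vectors $w(u)$ are distinct and satisfy (3.6), and Proposition 3.3 shows that (4.1) holds for at most $C'\gamma'^s$ solutions.

Each dyadic interval is covered by a bounded number of intervals of the form $[U,(1+\delta)U]$. So, by Proposition 3.2, the number of solutions with $h(u)\ge T_0$ is
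$$ O(s\log^2(2s)\,\gamma'^s)=O((8/e)^s). $$
By Lemma 4, at most $C_{T_0}^d$ solutions have $h(u)<T_0$. This proves the theorem.
\end{proof}

Note that the degree of $K$ enters only through the solutions whose height is less than an absolute constant.

\begin{Theorem}
Let $Q$ be a set of $t$ primes and let $a_1$, $a_2$, $a_3$ be nonzero integers. Then the equation
$$ a_1n_1+a_2n_2=a_3n_3 $$
has $O((8/e)^t)$ solutions in positive integers $n_1$, $n_2$, $n_3$ which have no common factor and have all their prime factors in $Q$. In particular, if $t$ exceeds an absolute constant, there are fewer than $3^t$ such solutions.
\end{Theorem}

\begin{proof}
Such a triple is determined by $x=n_1/n_3$ and $y=n_2/n_3$. Apply Theorem 1.1 with $K=\ratQ$, $S=Q\cup\{\infty\}$, $a=a_1/a_3$, and $b=a_2/a_3$.
\end{proof}

\begin{Theorem}
Let $L(s)$ be the largest value of $L(a,b,S)$ over all $K$, $a$, $b$, and $S$ with $|S|=s$. Then, for $s\ge2$,
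$$ \lfloor(s-2)/3\rfloor\le L(s)=O(s\log^2s). $$
\end{Theorem}

\begin{proof}
The upper bound is Proposition 3.2. By Chen's theorem \cite{Ch}, there are infinitely many primes $q$ for which $q+2$ has at most two prime factors. Let $n=\lfloor(s-2)/3\rfloor$, and choose odd primes $q_1,\dots,q_n$ of this kind with $q_{i+1}>(q_i+2)^2$. Take $K=\ratQ$ and $a=b=1$, and let $S$ be any set of $s$ places containing $\infty$, 2, and the prime factors of all the $q_i(q_i+2)$. Then $q_i/(q_i+2)$ is a solution of height $\log(q_i+2)>1$, and each of these heights is more than twice the one before.
\end{proof}

{\bf Comment 4.3 } \quad
A subexponential bound cannot be obtained by improving Proposition 3.3 alone. By the Gilbert--Varshamov bound (see \cite{vL}), there is a set of exponentially many words $(j_v)\in\{1,2,3\}^s$, any two of which differ in at least $s/3$ positions. The corresponding vectors $(\chi_{j_v,1})$ satisfy (3.6) in Case I with $T=s/3$. So the conjecture in \cite{EST} requires information about solutions of equal height beyond what is given by (2.3) and Lemma 2.

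\section{The case of consecutive integers}

For a set $Q$ of $t$ primes, let $N_1(Q)$ be the number of positive integers $n$ such that all the prime factors of $n(n+1)$ lie in $Q$. St\o rmer \cite{St} used Pell equations to show that $N_1(Q)\le3^t-2^t$. Lehmer \cite{Le} reduced the problem to $2^t-1$ Pell equations. By Carmichael's theorem on primitive divisors \cite{Ca}, each of these gives $O(t)$ values of $n$, so that $N_1(Q)=O(t2^t)$. In the other direction, Ha and Soundararajan \cite{HS} found arbitrarily large sets $Q$ with $N_1(Q)\gg\exp(t^{1/5}/\log t)$.

The factor $2^t$ in the Pell equation method counts the possible squarefree parts of $n(n+1)$. Our method makes no use of the squarefree part, and it gives a smaller base.

\begin{Theorem}
For every set $Q$ of $t$ primes, $N_1(Q)=O((8/5)^t)$.
\end{Theorem}

\begin{proof}
We can assume $t\ge1$. Take $K=\ratQ$, $S=Q\cup\{\infty\}$, and $a=b=1$. Each $n$ counted by $N_1(Q)$ gives the solution $u=-n$, whose height is $\log(n+1)$. For $q\in Q$ we have
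$$ \lambda_{q,1}(u)={\rm ord}_q(n)\log q,\qquad \lambda_{q,2}(u)={\rm ord}_q(n+1)\log q,\qquad \lambda_{q,3}(u)=0, $$
so that $u$ is not Type C for any prime. Let $w_n\in\Hil^t$ be obtained from $w(u)$ by deleting the coordinate at $\infty$. Then all coordinates of $w_n$ have the form $\chi_{j,\lambda}$ with $j\le2$, and
$$ \|w_n\|^2=\log(n(n+1))\le2\log(n+1). \eqno{(5.1)}$$
If $n<n'$, the coprime integers $\gcd(n,n')$ and $\gcd(n+1,n'+1)$ both divide $n'-n$, so that
$$ \langle w_n,w_{n'}\rangle=\log\gcd(n,n')+\log\gcd(n+1,n'+1)<\log n'. $$
Hence
$$ \|w_n-w_{n'}\|^2>\log(n(n+1))\ge2\log(n+1)-\log2. \eqno{(5.2)}$$

Now we use Case II, so that $\rho=1/2$. By Lemma 7 we can fix $\gamma'$ with $\gamma<\gamma'<8/5$. Define $\eta$, $C'$, $\delta$, and $T_0$ from $\gamma'$ as in the proof of Theorem 1.1. For $U\ge T_0$, (5.1) and (5.2) show that the vectors $w_n$ with $U\le\log(n+1)\le(1+\delta)U$ are distinct and satisfy (3.6) with $T=(1-\delta)U$. By Proposition 3.3 there are at most $C'\gamma'^t$ of them. Fewer than $e^{T_0}$ values of $n$ have $\log(n+1)<T_0$. So Proposition 3.2 gives
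$$ N_1(Q)\le e^{T_0}+O(t\log^2(2t)\,\gamma'^t)=O((8/5)^t), $$
as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS}
F. Beukers and H. P. Schlickewei, The equation $x+y=1$ in finitely generated groups, {\it Acta Arith.}, {\bf 78} (1996), 189--199.

\bibitem{Bl}
H. F. Blichfeldt, The minimum value of quadratic forms, and the closest packing of spheres, {\it Math. Ann.}, {\bf 101} (1929), 605--608.

\bibitem{BG}
E. Bombieri and W. Gubler, {\it Heights in Diophantine Geometry}, Cambridge University Press, 2006.

\bibitem{Ca}
R. D. Carmichael, On the numerical factors of the arithmetic forms $\alpha^n\pm\beta^n$, {\it Ann. of Math.}, {\bf 15} (1913), 30--70.

\bibitem{Ch}
J. R. Chen, On the representation of a larger even integer as the sum of a prime and the product of at most two primes, {\it Sci. Sinica}, {\bf 16} (1973), 157--176.

\bibitem{EST}
P. Erd\H os, C. L. Stewart, and R. Tijdeman, Some diophantine equations with many solutions, {\it Compositio Math.}, {\bf 66} (1988), 37--56.

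\bibitem{E1}
J.-H. Evertse, On equations in $S$-units and the Thue--Mahler equation, {\it Invent. Math.}, {\bf 75} (1984), 561--584.

\bibitem{E2}
J.-H. Evertse, An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma, {\it Acta Arith.}, {\bf 73} (1995), 215--248.

\bibitem{EG}
J.-H. Evertse and K. Gy\H ory, {\it Unit Equations in Diophantine Number Theory}, Cambridge University Press, 2015.

\bibitem{EGST}
J.-H. Evertse, K. Gy\H ory, C. L. Stewart, and R. Tijdeman, On $S$-unit equations in two unknowns, {\it Invent. Math.}, {\bf 92} (1988), 461--477.

\bibitem{FW}
G. Faltings and G. W\"ustholz, Diophantine approximations on projective spaces, {\it Invent. Math.}, {\bf 116} (1994), 109--138.

\bibitem{HS}
J. Ha and K. Soundararajan, Many solutions to the $S$-unit equation $a+1=c$, {\it Acta Math. Hungar.}, {\bf 160} (2020), 153--160.

\bibitem{HV}
H. A. Helfgott and A. Venkatesh, Integral points on elliptic curves and 3-torsion in class groups, {\it J. Amer. Math. Soc.}, {\bf 19} (2006), 527--550.

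\bibitem{HKPW}
N. Hirata-Kohno, M. Kawashima, A. Po\"els, and Y. Washio, $S$-unit equation in two variables and Pad\'e approximations, {\it Int. J. Number Theory}, {\bf 19} (2023).

\bibitem{Ho}
W. Hoeffding, Probability inequalities for sums of bounded random variables, {\it J. Amer. Statist. Assoc.}, {\bf 58} (1963), 13--30.

\bibitem{KS}
S. Konyagin and K. Soundararajan, Two $S$-unit equations with many solutions, {\it J. Number Theory}, {\bf 124} (2007), 193--199.

\bibitem{Le}
D. H. Lehmer, On a problem of St\"ormer, {\it Illinois J. Math.}, {\bf 8} (1964), 57--79.

\bibitem{vL}
J. H. van Lint, {\it Introduction to Coding Theory}, third edition, Springer, 1999.

\bibitem{ScSt}
R. Scott and R. Styer, Number of solutions to $a^x+b^y=c^z$ with $\gcd(a,b)>1$, arXiv preprint (2024).

\bibitem{St}
C. St\o rmer, Quelques th\'eor\`emes sur l'\'equation de Pell $x^2-Dy^2=\pm1$ et leurs applications, {\it Skrifter Videnskabsselskabet (Christiania), Mat.-Naturv. Kl.}, no. 2 (1897).

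\end{thebibliography}
\end{document}
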